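\documentclass[12pt]{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{adef}{Definition}

\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\newcommand{\supp}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ISWP}{\textup{\textbf{p-\#}}\textsc{Induced Subgraph With Property}}

\begin{document}

\title{Claws and Pfaffians: a complete classification of parameterised subgraph counting problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How hard is it to count the $k$-tuples of vertices of a graph that induce a labelled subgraph with a given property? We answer this question for every computable property, and more generally for the sum of any rational-valued graph invariant over the $k$-vertex induced subgraphs. The problem is fixed parameter tractable if the invariant is a linear combination of Pfaffians, each defined from a bounded number of distinguished vertices, and it is \#W[1]-hard in every other case. A local test on the values of the invariant decides which case applies. In particular, linear combinations of $k$-vertex subgraph counts are hard whenever their patterns contain unboundedly many disjoint claws, whatever the signs of the coefficients.
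\end{abstract}

\section{Introduction}

Jerrum and Meeks \cite{connected,families} proposed a common framework for parameterised subgraph counting. One fixes a property $\Phi$ of labelled graphs and considers the following problem.

\begin{quote}
\textit{Input:} A graph $G$ on $n$ vertices and an integer $k$. \\
\textit{Parameter:} $k$. \\
\textit{Question:} How many $k$-tuples of distinct vertices of $G$ induce a labelled graph with property $\Phi$?
\end{quote}

The labels allow the framework to express both induced and non-induced counting problems. In \cite{families} the problem was shown to be \#W[1]-complete for two families of properties defined by edge densities. That paper ends by asking for methods which also apply when the multicolour version of the problem is tractable, as it is for paths and matchings.

Much has been learned since. Counting copies of a single pattern is tractable precisely when its vertex cover number is bounded \cite{CM}. Curticapean, Dell and Marx \cite{CDM} proved that every problem in the framework is either in FPT or \#W[1]-hard. Their criterion concerns the coefficients in an expansion into homomorphism counts, and leaves open which properties satisfy it. For \emph{symmetric} properties, which ignore the labels, hardness has been established for non-trivial hereditary \cite{FR} and edge-monotone \cite{DMW,CN} properties, for properties that avoid many edge densities \cite{RSW,CN}, and for properties of the automorphism group \cite{CL}. Some of these results extend to numerical invariants with small support, or to monotone invariants with few values \cite{CN,DMW2}. All of them rest, in some form, on the hardness of the multicolour version.

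On the other side, Curticapean, D\"oring and Neuen \cite{CDN} found non-trivial tractable properties, based on scorpion graphs. They conjectured a vertex cover criterion for the symmetric case. They also pointed out that this criterion fails for general linear combinations of subgraph counts, since sums of principal minors of the adjacency matrix are easy to compute. We will see that such cancellations occur for labelled properties too. A classification of the whole framework must therefore determine which cancellations are possible.

In this paper we give such a classification, for all labelled properties and all rational-valued invariants (Theorem \ref{main}). Informally, it has two parts.
\begin{enumerate}
\item The problem is \#W[1]-hard whenever the invariant responds jointly to the insertion of many disjoint claws, where the centre of each claw may be a set of up to four vertices with the same neighbourhood.
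\item In every other case the invariant is a linear combination of Pfaffians, each defined from a bounded number of distinguished vertices, and the problem is in FPT.
\end{enumerate}
Thus one algorithm, which guesses boundedly many vertices and evaluates Pfaffians, solves every tractable problem of this kind. Curticapean's dichotomy for immanants \cite{immanants} is a result of similar flavour for weighted cycle covers; here the patterns are unrestricted.

Our starting points are the homomorphism expansion \cite{lovasz,CDM} and the representation of invariants by polynomials \cite{CN}. We do not compute any coefficient of the expansion. Instead we show that, when several vertices of a pattern are merged, either a derivative of an associated polynomial survives, or the terms responsible for the cancellation contain a new connection. Both outcomes bring us closer to a large minor. The description of the tractable cases uses classical invariant theory.

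The remainder of this section gives definitions, background, the main theorem and examples. Section \ref{construction} introduces the polynomials just mentioned. Section \ref{hard} contains the hardness argument and Section \ref{easy} the Pfaffian form. In Section \ref{conseq} we complete the proof and draw some consequences.

\subsection{Notation and definitions}

Graphs are simple unless stated otherwise, and \emph{disjoint} means vertex-disjoint. We write $N(v)$ for the neighbourhood of $v$, and $N(X)=\bigcup_{v\in X}N(v)$. A \emph{claw} is a subgraph, not necessarily induced, isomorphic to $K_{1,3}$. A \emph{branch vertex} has degree at least three. We write $H[v_1,\ldots,v_j]$ for the labelled graph induced by a tuple of vertices, and $[\,\cdot\,]$ for the indicator of a statement.

A \emph{$k$-vertex invariant} is a function $g$ from $k$-vertex graphs to $\mathbb{Q}$ that is constant on isomorphism classes. We set
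$$f_g(G)=\sum_{X\subseteq V(G),\ |X|=k} g(G[X]).$$

Any function on the graphs with vertex set $V$ is represented by a unique multilinear polynomial $p$ in variables $x_{uv}=x_{vu}$, for distinct $u,v\in V$. We identify monomials with graphs on $V$, and say that $H$ \emph{occurs} in $p$ if its coefficient is non-zero. We write $p_g$ for the polynomial of $g$ on $\{1,\ldots,k\}$. Then $f_g$ is a linear combination of counts of (not necessarily induced) $k$-vertex subgraphs, whose patterns are the graphs occurring in $p_g$. Every linear combination of $k$-vertex subgraph counts arises in this way.

For a partition $\Pi$ of $V$, we obtain a multilinear polynomial $p/\Pi$ on the vertex set $\Pi$ as follows: set $x_{uv}=0$ if $u$ and $v$ lie in the same part, set $x_{uv}=x_{PP'}$ if they lie in distinct parts $P$ and $P'$, and reduce using $x^2=x$. The \emph{weight} of a vertex of $\Pi$ is its size as a part. Suppose that $\Pi'$ refines $\Pi$. A \emph{splitting} of a graph $F$ on $\Pi$ is a graph on $\Pi'$ which has no edge inside a part of $\Pi$, and which becomes $F$ when the vertices in each part are merged and parallel edges are removed. We will often use the following immediate fact.

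\begin{quote}
\textbf{Splitting rule.} The coefficient of $F$ in $p/\Pi$ is the sum of the coefficients of its splittings in $p/\Pi'$. In particular, if $F$ occurs then so does one of its splittings.
\end{quote}

\subsection{Parameterised counting complexity}

We refer to \cite{FG} for the classes FPT and \#W[1]. Hardness is always with respect to fpt Turing reductions. For each invariant $g$ there is a unique finite expansion
$$f_g(G)=\sum_F a(F)\hom(F,G),$$
where $F$ ranges over isomorphism types and $\hom(F,G)$ is the number of homomorphisms from $F$ to $G$; it can be computed from $g$ \cite{lovasz,CDM}. Let $\supp(g)$ be the set of graphs $F$ with $a(F)\neq0$. We use the following case of the dichotomy for graph motif parameters.

\begin{thm}[\cite{CDM}]\label{cdm}
Let $g_k$ be a $k$-vertex invariant for each $k$, with $k\mapsto g_k$ computable. If all graphs in $\bigcup_k\supp(g_k)$ have treewidth at most $t$, where $t\geq1$, then $f_{g_k}(G)$ can be computed in time $h(k)n^{t+1}$ for a computable function $h$. If their treewidth is unbounded, then computing $f_{g_k}(G)$, with parameter $k$, is \#W[1]-hard.
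\end{thm}

\subsection{Treewidth}

Recall that treewidth does not increase when we take minors, that graphs of treewidth at most $t$ are $(t+1)$-colourable, and that $K_{t+1,t+1}$ has treewidth $t+1$. A graph with at most $N$ disjoint claws has treewidth at most $4N+2$, since deleting the vertices of a maximal collection of disjoint claws leaves maximum degree at most two. We need two further facts.

\begin{lma}[\cite{RS}]\label{EP}
Any family of connected subgraphs of a graph of treewidth at most $t$ either has $m$ disjoint members, or is met by a set of at most $(t+1)(m-1)$ vertices.
\end{lma}

\begin{lma}\label{leaves}
Let $b\geq 3$. A connected graph with $b$ disjoint claws, or with $b^3$ branch vertices, has a subtree with at least $b$ leaves.
\end{lma}
\begin{proof}
A set of $b$ disjoint claws extends to a spanning tree with at least $b$ branch vertices, and hence at least $b$ leaves. Now suppose that there are $b^3$ branch vertices. If some degree is at least $b$, take a star. Otherwise each ball of radius two has at most $b^2$ vertices, so we can choose $b$ branch vertices at pairwise distance at least three. These are the centres of disjoint claws.
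\end{proof}

\subsection{The Model}\label{model}

Following \cite{connected,families}, a labelled graph is a pair $(H,\pi)$, where $\pi$ is a bijection from $\{1,\ldots,k\}$ to $V(H)$. A property is a computable family $\Phi=(\phi_1,\phi_2,\ldots)$, where $\phi_k$ is a $\{0,1\}$-valued function on labelled $k$-vertex graphs. The problem in the introduction is called \ISWP$(\Phi)$, and it belongs to \#W[1] \cite{connected}. Its output is $f_{g_k}(G)$, where
\begin{equation}\label{symm}
g_k(H)=\sum_\pi\phi_k(H,\pi).
\end{equation}
It therefore suffices to classify families of invariants. The following two definitions describe the hard and the easy side.

\begin{adef}
Let $g$ be a $k$-vertex invariant. A \emph{claw test} of size $m$ consists of a $k$-vertex graph $H$ and disjoint vertex sets $Z_1,\ldots,Z_m,L_1,\ldots,L_m$ such that, for each $i$,
\begin{itemize}
\item $1\leq|Z_i|\leq4$ and $|L_i|=3$;
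\item all vertices of $Z_i$ have the same neighbourhood, which avoids $L_i$.
\end{itemize}
For $B\subseteq L=\bigcup_iL_i$, let $H+B$ be obtained by joining each vertex of $B\cap L_i$ to all of $Z_i$. The \emph{value} of the test is $\sum_{B\subseteq L}(-1)^{|B|}g(H+B)$. The \emph{claw number} $\nu(g)$ is the largest size of a test with non-zero value, or $0$ if there is none.
\end{adef}

\begin{adef}
A \emph{Pfaffian invariant with $c$ roots} is an invariant of the form
$$g(H)=\sum_{r} w(H[r])\,\Pf(M_{H,r}).$$
Here $r$ ranges over the $c$-tuples of distinct vertices of $H$, and $w$ is a rational-valued function on labelled graphs. The rational matrix $M_{H,r}$ is skew-symmetric, with two consecutive indices for each vertex outside $r$. Its $2\times2$ block at $(u,v)$ depends only on $H[r,u,v]$ if $u\neq v$, and only on $H[r,u]$ if $u=v$.
\end{adef}

The Pfaffian does not depend on the order of the vertices, since exchanging two of them is an even permutation of the indices. The determinant of the adjacency matrix is a Pfaffian invariant with no roots, and the indicator of scorpion graphs is one with three roots. For a Pfaffian invariant $g$ it is easy to compute $f_g(G)$. For each $r$ we take the coefficient of $z^{k-c}$ in $\Pf(J+zM_{G,r})$, where $J$ is block diagonal with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

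\begin{thm}\label{main}
Let $g_k$ be a $k$-vertex invariant for each $k$, with $k\mapsto g_k$ computable. The following are equivalent.
\begin{enumerate}
\item The claw numbers $\nu(g_k)$ are bounded.
\item For some $c$, every $g_k$ is a linear combination of Pfaffian invariants with at most $c$ roots.
\item The graphs in $\bigcup_k\supp(g_k)$ have bounded treewidth.
\end{enumerate}
If $\nu(g_k)\leq N$ for all $k$, then $f_{g_k}(G)$ can be computed in time $h(k)n^{4N+3}$ for a computable function $h$. If the claw numbers are unbounded, then computing $f_{g_k}(G)$ is \#W[1]-hard.

In particular, \ISWP$(\Phi)$ is in FPT if the invariants \eqref{symm} have bounded claw number, and is \#W[1]-complete otherwise.
\end{thm}

\subsubsection*{Examples}

\paragraph*{A hard problem whose multicolour version is easy.}
For the problem of counting matchings, $g_k(H)$ is a positive multiple of the number of perfect matchings of $H$. Let $H$ be the edgeless graph on $k=6m$ vertices, and take $|Z_i|=3$ for all $i$. Then $H+B$ has a perfect matching only when $B=L$. So $\nu(g_k)\geq m$, and we recover the hardness result of \cite{matchings}.

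\paragraph*{An easy labelled property with large vertex covers.}
Let $k=s^2+1$ with $s\geq4$. Write $A_r$ for the adjacency matrix of the subgraph induced by $N(r)$. Set $\phi_k(H,\pi)=1$ if $r=\pi(1)$ has degree $s$, and the labels of its neighbours form one of the lexicographically first $s!+\det A_r$ subsets of $\{2,\ldots,k\}$ of size $s$. This makes sense because $0\leq s!+\det A_r\leq2\cdot s!\leq\binom{s^2}{s}$. For other values of $k$ set $\phi_k=0$. Then
$$g_k(H)=s!\,(k-1-s)!\sum_{r:\ \deg r=s}(s!+\det A_r).$$
For every $z\in\mathbb{Q}$, both $\sum_rz^{\deg r}$ and $\sum_rz^{\deg r}\det A_r$ are Pfaffian invariants with one root. By interpolation $g_k$ is a linear combination of these, so the problem is in FPT. However, the wheel with $s$ spokes (together with isolated vertices) occurs in $p_{g_k}$: only its centre can play the part of $r$, and its rim has coefficient $\pm2$ in the determinant. So vertex covers do not govern the labelled model.

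\section{The construction}\label{construction}

Throughout this section and the next, $g$ is a fixed $k$-vertex invariant. We associate with every graph $F$ a polynomial $Q_F$, whose value at $\one=(1,\ldots,1)$ determines the coefficient $a(F)$. We then study how these polynomials behave when vertices are merged.

\subsection{Definition of the construction}

A \emph{weighting} of $F$ assigns positive integers $\kappa_v$, with sum $k$, to its vertices. Let $\Gamma(F,\kappa)$ be the coefficient of $F$ in $p_g/\Pi$, where the parts of $\Pi$ are indexed by $V(F)$ and have sizes $\kappa_v$. By M\"obius inversion,
\begin{equation}\label{gamma}
\Gamma(F,\kappa)=\sum_{A\subseteq E(F)}(-1)^{|E(F)\setminus A|}g(F_A^{\kappa}),
\end{equation}
where $F_A^\kappa$ is obtained from the graph $(V(F),A)$ by replacing each vertex $v$ with an independent set of size $\kappa_v$, and each edge with a complete bipartite graph. Put $\omega(j)=(-1)^{j-1}/j$, and define
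$$Q_F(y)=\sum_{\kappa}\Gamma(F,\kappa)\prod_{v\in V(F)}\omega(\kappa_v)\,y_v^{\kappa_v},$$
the sum being over all weightings of $F$. For $W\subseteq V(F)$, write $\partial_W=\prod_{w\in W}\partial/\partial y_w$. We call the pair $(F,W)$ \emph{live} if $\partial_WQ_F(\one)\neq0$. A live pair has $|V(F)|\leq k$.

\subsection{Properties of the construction}

We first express the claw number in these terms.

\begin{lma}\label{tests}
The claw number $\nu(g)$ is the largest number of disjoint claws in a graph that occurs in $p_g/\Pi$ for some $\Pi$. This maximum is attained with centres of weight at most four and all other vertices of weight one.
\end{lma}
\begin{proof}
Given a claw test, let $\Pi$ consist of the sets $Z_i$ and singletons. Consider the derivative of $p_g/\Pi$ with respect to the $3m$ variables joining each $Z_i$ to $L_i$. Up to sign, the value of the test is the value of this derivative at the $0/1$ point given by $H$. The derivative is non-zero at some $0/1$ point if and only if some graph occurring in $p_g/\Pi$ contains the $m$ claws.

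Conversely, suppose that a graph with $m$ disjoint claws occurs in some $p_g/\Pi$. By the splitting rule we may assume that all parts other than the centres are singletons. This gives a test with non-zero value, except that the sets $Z_i$ may be too large. We shrink them one at a time.

Suppose that $Z_1=\{u_1,\ldots,u_z\}$ with $z>4$. Introduce commuting variables $\xi_B$ for the eight subsets $B\subseteq L_1$. Define a linear functional $\Psi$ on homogeneous polynomials of degree $z$ as follows: to obtain $\Psi(\xi_{B_1}\cdots\xi_{B_z})$, join each $u_l$ to $B_l$, and take the alternating sum over the other $m-1$ claws. This is well defined because $g$ is an invariant and the $u_l$ have the same neighbourhood.

The value of the test is $\Psi(\delta_z)$, where $\delta_j=\sum_B(-1)^{|B|}\xi_B^j$. Now $\delta_j$ is the difference between the $j$th power sums of two quadruples of variables. By Newton's identities, $\delta_z$ lies in the ideal generated by $\delta_1,\ldots,\delta_4$. Hence $\Psi(\delta_j\xi_{B_{j+1}}\cdots\xi_{B_z})\neq0$ for some $j\leq4$ and some sets $B_l$. Join $u_l$ to $B_l$ for each $l>j$, and replace $Z_1$ with $\{u_1,\ldots,u_j\}$. The new test has non-zero value.
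\end{proof}

In the next lemmas, $\cP$ is any non-empty class of graphs that is closed under taking subgraphs and contains $\supp(g)$.

\begin{lma}\label{vanish}
We have $Q_F(\one)=\aut(F)\,a(F)$. Moreover, suppose that $F[U]\notin\cP$. Then, for any fixed positive weights outside $U$,
\begin{equation}\label{fibre}
\sum_\kappa\Gamma(F,\kappa)\prod_{u\in U}\omega(\kappa_u)=0,
\end{equation}
the sum being over weightings that extend them. In particular, $Q_F(y)=0$ whenever $y$ is constant on $U$.
\end{lma}
\begin{proof}
For non-negative integers $n_v$, we evaluate $\sum_A(-1)^{|E(F)\setminus A|}f_g(F_A^{n})$ using first the definition of $f_g$ and then its expansion. This gives a polynomial identity
$$\sum_{\kappa}\Gamma(F,\kappa)\prod_{v\in V(F)}\binom{n_v}{\kappa_v}=\sum_{F'}a(F')\sum_\theta\prod_{u\in V(F')}n_{\theta(u)}.$$
On the left we allow zero weights, with $\Gamma$ given by \eqref{gamma}. On the right, $\theta$ ranges over the homomorphisms from $F'$ to $F$ whose image includes every edge of $F$.

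Extract the terms of degree exactly one in $n_u$ for each $u\in U$. The coefficient of $n$ in $\binom nj$ is $\omega(j)$ for $j\geq1$, and zero for $j=0$. On the right, each vertex of $U$ must have exactly one preimage, so $F'$ contains a copy of $F[U]$. If $U=V(F)$ then $\theta$ is an isomorphism, which gives the first claim. If $F[U]\notin\cP$ then the right-hand side vanishes. Since the products $\prod_{v\notin U}\binom{n_v}{\kappa_v}$ are linearly independent, \eqref{fibre} follows. The last claim holds because the total weight on $U$ is the same in all terms of \eqref{fibre}.
\end{proof}

In particular, $(F,\emptyset)$ is live for every $F\in\supp(g)$. The next argument is the multilinear case of Alon's Combinatorial Nullstellensatz \cite{alon}.

\begin{lma}\label{colour}
If $(F,W)$ is live, then every map $V(F)\setminus W\to\{0,1\}$ extends to a map $V(F)\to\{0,1\}$ for which both colour classes induce graphs in $\cP$. In particular, $F-W\in\cP$.
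\end{lma}
\begin{proof}
Let $P(\varepsilon)$ be the homogeneous part of degree $|W|$ of $Q_F(\one+\varepsilon)$. Suppose that $\varepsilon$ is constant on a set $U$ with $F[U]\notin\cP$. Then $Q_F(\one+s\varepsilon)=0$ for all $s$, and so $P(\varepsilon)=0$. It therefore suffices to find an extension at which $P$ is non-zero. The alternating sum of $P$ over all $2^{|W|}$ extensions is the coefficient of $\prod_{w\in W}\varepsilon_w$ in $P$. This is $\partial_WQ_F(\one)$, which is non-zero.
\end{proof}

Given $h\in V(F)$ and sets $N_1,\ldots,N_j$ with union $N(h)$, let $F(N_1,\ldots,N_j)$ be obtained by replacing $h$ with $j$ pairwise non-adjacent vertices having these neighbourhoods. The sets may overlap or be empty.

\begin{lma}\label{derivative}
With $y_h$ substituted for the variable of each new vertex,
$$y_h\frac{\partial Q_F}{\partial y_h}=\sum_{j\geq1}\frac{(-1)^{j-1}}{j!}\sum_{N_1\cup\cdots\cup N_j=N(h)}Q_{F(N_1,\ldots,N_j)}.$$
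\end{lma}
\begin{proof}
Let $\lambda=\log(1+y_hz)$, a formal power series in $z$. In the definition of $Q_F$, the factor belonging to $h$ is the coefficient of $z^{\kappa_h}$ in $\lambda$. By the splitting rule, the inner sum above is given by the same formula with $\lambda^j$ in place of $\lambda$. The result follows from
$$\sum_{j\geq1}\frac{(-1)^{j-1}}{j!}\lambda^j=1-\frac{1}{1+y_hz}=y_h\frac{\partial\lambda}{\partial y_h}.\qedhere$$
\end{proof}

We can now prove the key property of the construction. Let $X$ be an independent set in $F$. To \emph{replace} $X$ is to delete it and add an independent set $X'$ of new vertices with $N(X')=N(X)$.

\begin{lma}\label{exchange}
Let $(F,W)$ be live, and let $X$ be an independent set disjoint from $W$. Let $R,K_1,\ldots,K_D$ be disjoint subsets of $V(F)\setminus X$ whose union contains $N(X)$, and suppose that $N(X)$ meets every $K_i$. If $d\geq2$ and $D\geq2^{|R|}d$, then we can replace $X$ by a set $X'$ so that, for the resulting graph $F'$ and some $x\in X'$, one of the following holds:
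\begin{enumerate}
\item $(F',W)$ is live and $x$ has neighbours in at least two of the sets $K_i$;
\item $(F',W\cup\{x\})$ is live and $x$ has neighbours in at least $d$ of the sets $K_i$.
\end{enumerate}
\end{lma}
We call $x$ a \emph{link} in the first case and a \emph{hub} in the second.
\begin{proof}
Suppose that the first outcome is impossible. Among the replacements for which $(F',W)$ is live, of which $F$ itself is one, choose $F'$ with as many vertices as possible and, subject to this, as few edges as possible. Each vertex of $X'$ has neighbours in at most one set $K_i$. So there are distinct vertices $x_1,\ldots,x_D\in X'$ such that $A_i=N(x_i)\cap K_i$ is non-empty. By the pigeonhole principle we may assume that $x_1,\ldots,x_d$ have the same set $T$ of neighbours in $R$. Merge them into one vertex $h$, with neighbourhood $T\cup A_1\cup\cdots\cup A_d$, to obtain $F^*$.

Apply Lemma \ref{derivative} to $F^*$ and $h$, differentiate by $\partial_W$, and evaluate at $\one$. The left-hand side becomes $\partial_{W\cup\{h\}}Q_{F^*}(\one)$. Consider a non-zero term on the right. Its graph $F^*(N_1,\ldots,N_j)$ is also obtained by replacing $X$, and forms a live pair with $W$. Hence no $N_l$ meets two of the sets $A_i$, and so $j\geq d$. By the maximality of $|V(F')|$ we have $j=d$. After reordering, $N_i=A_i\cup T_i$ with $T_i\subseteq T$, and the minimality of $|E(F')|$ gives $T_i=T$.

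The non-zero terms are therefore exactly the $d!$ terms that reproduce $F'$. Thus
$$\partial_{W\cup\{h\}}Q_{F^*}(\one)=(-1)^{d-1}\partial_WQ_{F'}(\one)\neq0,$$
and the second outcome holds for $F^*$ and $h$.
\end{proof}

\section{Hardness results}\label{hard}

In this section we bound $\nu(g)$ in terms of the treewidth of the graphs in $\supp(g)$. After a structural lemma in Section \ref{aux}, we show in Section \ref{trees} that these graphs contain few disjoint trees with many leaves. In Section \ref{claws} we deduce that they contain few disjoint claws. None of the bounds depends on $k$ or $g$.

\subsection{Auxiliary results}\label{aux}

\begin{lma}\label{cells}
For all $t$, $s$ and $D\geq2$ there exist $m$ and $b\geq3$ with the following property. If $F$ has treewidth at most $t$ and contains $m$ disjoint trees with at least $b$ leaves each, then $F$ has disjoint vertex sets $R,K_1,\ldots,K_D,X_1,\ldots,X_D$ such that
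\begin{enumerate}
\item $|R|\leq2t+2$, each $F[K_i]$ is connected, and $|X_i|=s$;
\item each vertex of $X_i$ has a neighbour in $K_i$, and none outside $K_i\cup R$.
\end{enumerate}
\end{lma}
\begin{proof}
Take $b=(t+1)(s+3)$ and $m$ sufficiently large. Let $S_1,\ldots,S_m$ be the trees, and fix a tree decomposition of width at most $t$, with underlying tree $T$. The nodes whose bags meet $S_i$ form a subtree $T_i$, and each node lies in at most $t+1$ of these subtrees. Their intersection graph is chordal and so is $(t+1)$-colourable. We may therefore keep at least $m/(t+1)$ of them that are pairwise disjoint. Enlarge these to subtrees $T_i'$ that partition $V(T)$. Contracting them gives a tree, so at least half of them are left by at most two edges of $T$. Keep only these.

Let $Y_i$ be the union of the bags of $T_i'$. Let $B_i$ consist of the vertices of $Y_i$ that also appear in a bag outside $T_i'$. Then $|B_i|\leq2t+2$ and $V(S_i)\subseteq Y_i\setminus B_i$. Every neighbour of a vertex in $Y_i\setminus B_i$ lies in $Y_i$, and $Y_i\cap Y_j=B_i\cap B_j$ for $i\neq j$. By the sunflower lemma \cite{ER}, or by the pigeonhole principle if many of the $B_i$ coincide, we can keep $D$ indices for which all intersections $B_i\cap B_j$ equal one set $R$. The sets $Y_i\setminus R$ are now disjoint.

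Let $C_i$ be the component of $F[Y_i\setminus R]$ containing $S_i$. Extend $S_i$ to a spanning tree of $C_i$, which still has at least $b$ leaves. At least $(t+1)s$ of these lie outside $B_i$, and among them we can choose a set $X_i$ of size $s$ that is independent in $F$. The sets $K_i=V(C_i)\setminus X_i$ are as required.
\end{proof}

\subsection{Trees with many leaves}\label{trees}

\begin{thm}\label{notrees}
For every $t$ there exist $m$ and $b\geq3$ such that, if all graphs in $\supp(g)$ have treewidth at most $t$, then none of them contains $m$ disjoint trees with at least $b$ leaves each.
\end{thm}
\begin{proof}
Put
$$d=2t+2,\qquad D_0=2^{2t+2}d,\qquad D=(t+1)D_0,\qquad s=\tbinom D2+2t\tbinom Dd+1,$$
and take $m$ and $b$ from Lemma \ref{cells}. Let $\cP$ be the class of graphs of treewidth at most $t$. Suppose that $F\in\supp(g)$ contains the trees, and let $R$, $K_i$ and $X_i$ be given by that lemma.

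Starting from the live pair $(F,\emptyset)$, we apply Lemma \ref{exchange} in $s$ rounds, writing $(F,W)$ for the current pair. Each round replaces only vertices from the sets $X_i$. It therefore leaves intact $R$, the graphs $F[K_i]$, the unused vertices of the $X_i$, and all earlier links and hubs, together with the edges among them. The set $W$ consists of the hubs.

We maintain a graph $\Lambda$ on $\{1,\ldots,D\}$. Whenever a link is created, we add one edge $ij$ such that the link has neighbours in $K_i$ and $K_j$. Thus $\Lambda$ is a minor of $F-W$, and has treewidth at most $t$ by Lemma \ref{colour}. So $\Lambda$ always has an independent set of size $D_0$. In each round we take such a set, form $X$ by choosing an unused vertex of $X_i$ for each of its members $i$, and apply Lemma \ref{exchange} to the corresponding sets $K_i$.

Each link adds a new edge to $\Lambda$, so there are at most $\binom D2$ links, and more than $2t\binom Dd$ hubs. Hence there are $2t+1$ hubs which all have neighbours in the same $d$ sets $K_i$. Colour $t+1$ of these sets with colour $0$ and the other $t+1$ with colour $1$, and colour the rest of $F-W$ arbitrarily. However we extend this colouring to $W$, some $t+1$ of our hubs receive the same colour. That colour class then has a $K_{t+1,t+1}$ minor, contradicting Lemma \ref{colour}.
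\end{proof}

\subsection{Claws}\label{claws}

We now repeat the argument, using the conclusion of Theorem \ref{notrees} in place of the bound on treewidth.

\begin{thm}\label{noclaws}
For every $t$ there exists $c$ such that, if all graphs in $\supp(g)$ have treewidth at most $t$, then none of them contains $c$ disjoint claws.
\end{thm}
\begin{proof}
Take $m$ and $b$ from Theorem \ref{notrees}. Let $\cP$ be the class of graphs that do not contain $m$ disjoint trees with at least $b$ leaves each, so that $\supp(g)\subseteq\cP$. Suppose that $F\in\supp(g)$ has $c$ disjoint claws. By Lemma \ref{EP}, some set $R$ of at most $(t+1)(m-1)$ vertices meets every subtree with at least $b$ leaves. By Lemma \ref{leaves}, each component of $F-R$ has fewer than $b$ disjoint claws. So at least $(c-|R|)/b$ components contain a claw.

Again we modify a live pair $(F,W)$, starting with $W=\emptyset$. A \emph{piece of level $j$} is a component of $F-R$ that avoids $W$ and has at least $j$ branch vertices, where degrees are measured in $F-R$. Put $d=2b$ and $D=2^{|R|}d$. In one round we take $D$ unused pieces $C_1,\ldots,C_D$ of level $j\geq1$. In each we choose a vertex $x_i$ such that $K_i=C_i-x_i$ is connected, preferring a vertex that is not a branch vertex. We then apply Lemma \ref{exchange} with $X=\{x_1,\ldots,x_D\}$. No other component of $F-R$ is affected.

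Suppose that a link is created. We claim that its component is a piece of level $j+1$. The graph $C_i$ has a spanning tree with at least three leaves, and each of these was a candidate for $x_i$. So if $x_i$ is a branch vertex, then $C_i$ has at least three branch vertices. In either case $K_i$ contains at least $\max(j-1,\min(j,2))$ branch vertices of $C_i$. Their degrees do not decrease when $X$ is replaced. The component of the link contains two of the sets $K_i$, and $2\max(j-1,\min(j,2))\geq j+1$, which proves the claim. We keep this piece, and never use the rest of $C_1,\ldots,C_D$ again.

If a hub is created, it has at least $2b$ neighbours in the sets $K_i$, and we never use any of these sets again. The hubs are therefore the centres of disjoint stars, each with $2b$ leaves outside $W$. Colour $b$ leaves of each star with each of the two colours. If there were $2m-1$ hubs, then every extension to $W$ would have $m$ disjoint copies of $K_{1,b}$ in one colour class, contradicting Lemma \ref{colour}. So at most $2m-2$ rounds create hubs.

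It follows that $M$ pieces of level $j$ yield at least $\lfloor M/D\rfloor-2m$ pieces of level $j+1$. If $c$ is sufficiently large in terms of $t$, we eventually obtain $m$ pieces of level $b^3$. By Lemma \ref{leaves} we then have $F-W\notin\cP$, again contradicting Lemma \ref{colour}.
\end{proof}

It remains to pass from $\supp(g)$ to the claw number.

\begin{lma}\label{fourth}
If no graph in $\supp(g)$ contains $c$ disjoint claws, then $\nu(g)<c^4$.
\end{lma}
\begin{proof}
Let $\cP$ be the class of graphs without $c$ disjoint claws. Say that $j$ is \emph{attained} if, for some $F$ and $\kappa$ with $\Gamma(F,\kappa)\neq0$, the graph $F$ has $c^j$ disjoint claws whose leaves have weight one and whose centres have weight at most $j$. If $\nu(g)\geq c^4$, then $4$ is attained by Lemma \ref{tests}.

Suppose that $j\geq2$ is attained. Divide the claws into $c^{j-1}$ batches of size $c$, and treat the batches in turn. If some centre in a batch has weight less than $j$, keep that claw. Otherwise let $U$ be the vertex set of the batch, so that $F[U]\notin\cP$. By \eqref{fibre}, there is a weighting $\kappa'\neq\kappa$ that agrees with $\kappa$ outside $U$ and has $\Gamma(F,\kappa')\neq0$. The total weight on $U$ is unchanged and no leaf can have lost weight, so some centre now has weight less than $j$. Use the splitting rule to split the leaves of that claw into vertices of weight one, and keep a claw with that centre and three of these vertices as leaves. Claws outside the batch are unaffected. Thus $j-1$ is attained.

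Finally, if $1$ is attained, then \eqref{fibre} for the vertex set of the $c$ claws has exactly one term, which is non-zero. This is a contradiction.
\end{proof}

\section{The tractable problems}\label{easy}

We now show that bounded claw number is equivalent to a Pfaffian form with boundedly many roots. After three lemmas in Section \ref{easy-aux}, we reduce in Section \ref{two} to polynomials that are quadratic at almost every vertex. In Section \ref{pfaff} we identify these polynomials.

\subsection{Auxiliary results}\label{easy-aux}

\begin{lma}\label{pf-claw}
A Pfaffian invariant with $c$ roots has claw number at most $c$.
\end{lma}
\begin{proof}
Fix a claw test of size greater than $c$, and a tuple $r$ of roots. Some set $Z_i\cup L_i$ avoids $r$. Fix the choices at the other claws. The entries of $M_{H+B,r}$ between $Z_i$ and $L_i$ are affine functions of the three indicators describing $B\cap L_i$, and the other entries are constant. Choose $z\in Z_i$, and subtract its two rows and columns from those of each other vertex of $Z_i$. This preserves the Pfaffian, and the indicators now appear only in the two rows and columns of $z$. The Pfaffian thus has degree at most two in the three indicators, and its alternating sum vanishes.
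\end{proof}

In what follows, the vertex set of a multilinear polynomial $p$ is divided into \emph{classes}. We define $\nu(p)$ to be the largest number of disjoint claws in a graph occurring in $p/\Pi$, over all partitions $\Pi$ that refine the classes. With a single class, Lemma \ref{tests} gives $\nu(p_g)=\nu(g)$. We call $p$ \emph{class-invariant} if it is invariant under permutations of each class.

A \emph{condition of size $s$} on a graph is given by a set $T$ of at most $s$ vertices. It prescribes, for some vertices of $T$, their exact neighbourhoods, which must be subsets of $T$. A function on graphs is \emph{$s$-local} if it is a linear combination of indicators of such conditions. The product of an $s$-local and an $s'$-local function is $(s+s')$-local.

\begin{lma}\label{local}
Suppose that $R(H)$ is a set of at most $c$ vertices for each graph $H$ occurring in $p$, and that $[v\in R(H)]$ is $s$-local for each vertex $v$. Let $p_R$ be the sum of the terms of $p$ with $R(H)=R$. Then $\nu(p_R)\leq\nu(p)+cs$.
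\end{lma}
\begin{proof}
On graphs occurring in $p$ we have
$$[R(H)=R]=\sum_{R'\supseteq R,\ |R'|\leq c}(-1)^{|R'\setminus R|}\prod_{v\in R'}[v\in R(H)],$$
which is $cs$-local. By linearity it suffices to consider the sum $p'$ of the terms of $p$ that satisfy one condition, given by a set $T$ with $|T|\leq cs$. Suppose that a graph with $m$ disjoint claws occurs in $p'/\Pi$. Refine $\Pi$ to $\Pi'$ by making the vertices of $T$ singletons. Some splitting $F$ occurs in $p'/\Pi'$, and it has at least $m-cs$ disjoint claws. As the vertices of $T$ are singletons, either all or none of the splittings of $F$ on the original vertex set satisfy the condition. Hence $F$ has the same coefficient in $p/\Pi'$, and $m-cs\leq\nu(p)$.
\end{proof}

A \emph{tail} in a graph occurring in $p/\Pi$ is a path $aub$ in which $a$ has degree one and weight one.

\begin{lma}\label{tails}
Let $p$ be class-invariant with $\rho$ classes, and suppose that no graph occurring in $p$ has an isolated vertex. If $\Pi$ refines the classes, then every graph occurring in $p/\Pi$ has fewer than $3\nu(p)+2\rho+3$ disjoint tails.
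\end{lma}
\begin{proof}
Otherwise we can form $\nu(p)+1$ triples of tails such that, in each triple $a_iu_ib_i$ ($i=1,2,3$), the vertices $a_i$ belong to one class. We turn the triples into claws one at a time.

Merge $a_1,a_2,a_3$ into one part. If the resulting graph occurs, it has a claw with leaves $u_1,u_2,u_3$. If not, the coefficients of its splittings sum to zero. The six splittings that match the $a_i$ with the $u_i$ have the same non-zero coefficient, so some other splitting occurs. In this splitting no $a_i$ is isolated, so there are at least four edges between $\{a_1,a_2,a_3\}$ and $\{u_1,u_2,u_3\}$. Then some $u_i$ is adjacent to $b_i$ and to two of $a_1,a_2,a_3$, and is the centre of a claw. In both cases nothing changes outside the triple. We obtain $\nu(p)+1$ disjoint claws, a contradiction.
\end{proof}

\subsection{Reduction to degree two}\label{two}

For the rest of this section we assume that $\nu(g)\leq N$, and \emph{bounded} means bounded by a function of $N$. We allow polynomials that are not multilinear, and regard their monomials as loopless multigraphs.

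\begin{lma}\label{degree-two}
As a function on graphs with vertex set $\{1,\ldots,k\}$, the invariant $g$ is a sum of terms $[H\text{ agrees with }\chi]\cdot\widetilde q$ of the following kind.
\begin{enumerate}
\item The vertex set is partitioned into $R$, $Y$, $I$ and $U$, where $R$ and $Y$ have bounded size, and $\chi$ prescribes all adjacencies that involve $R$. The set $U$ is divided into classes $U_i$ according to neighbourhoods in $R$.
\item The polynomial $\widetilde q$ has vertex set $U\cup Y$ and is invariant under permutations of each $U_i$. Each of its monomials has degree two at every vertex of $U$, and degree one at every vertex of $Y$.
\item For some bounded $M\geq1$, the polynomial $\widetilde q$ becomes zero if we choose any $M$ disjoint pairs $\{u,u'\}$, each inside a class $U_i$, and substitute $x_{uu'}=0$ and $x_{uw}=x_{u'w}$ for all other $w$.
\end{enumerate}
\end{lma}
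\begin{proof}
\emph{Choosing $R$.} Put $\Delta=4N+2$. For $H$ occurring in $p=p_g$, let $R(H)$ consist of the vertices that have degree greater than $\Delta$, or have at least three neighbours of degree at most $\Delta$. Then $H-R(H)$ has maximum degree at most two. There is a set $S$ of at most $4N$ vertices such that $H-S$ has maximum degree at most two. Every vertex of $R(H)$ either lies in $S$, or is adjacent to a vertex of $S$ of degree at most $\Delta$. So $|R(H)|\leq4N(\Delta+1)$. The indicator $[\deg v\leq\Delta]$ is $(\Delta+1)$-local, and by summing over the possible neighbourhoods of $v$ of size at most $\Delta$ we see that $[v\in R(H)]$ is $(\Delta+1)^2$-local. By Lemma \ref{local}, $p=\sum_Rp_R$ with each $\nu(p_R)$ bounded.

Fix $R$ and $\chi$, and let $q$ be obtained from $p_R$ by substituting the values prescribed by $\chi$. Divide the remaining vertices into classes according to their neighbourhoods in $R$. Then $q$ is class-invariant, its monomials have maximum degree at most two, and $\nu(q)\leq\nu(p_R)$.

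\emph{Choosing $I$.} Let $q_I$ be the sum of the terms of $q$ whose set of isolated vertices is exactly $I$, regarded as a polynomial on the other vertices. By inclusion-exclusion, $q_I$ is a linear combination of polynomials obtained from $q$ by setting all variables at some set $I'\supseteq I$ to zero. None of these has a larger value of $\nu$ than $q$, as we see by making the vertices of $I'$ singletons in $\Pi$. So $\nu(q_I)$ is bounded.

\emph{Choosing $Y$.} For $H$ occurring in $q_I$, let $Y(H)$ be the set of ends of those components that are paths with at least three vertices. This set has bounded size by Lemma \ref{tails}, and $[v\in Y(H)]$ is $3$-local. Let $q_{I,Y}$ be the sum of the terms with $Y(H)=Y$, and make each vertex of $Y$ a class of its own. By Lemmas \ref{local} and \ref{tails}, there is a bounded $m$ such that no graph occurring in $q_{I,Y}/\Pi$, for any $\Pi$ refining the classes, has $m$ disjoint claws or $m$ disjoint tails.

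In a monomial of $q_{I,Y}$, the components are cycles, single edges, and paths with both ends in $Y$. Obtain $\widetilde q$ by squaring the variable of each component that is a single edge. This does not change the values at $0/1$ points, and the first two conditions hold.

\emph{The third condition.} Put $M=34m$, and suppose that some multigraph survives the substitution for $M$ pairs. Its $M$ merged vertices have degree four, and all other degrees are at most two. A ball of radius two has at most $17$ vertices, so we can choose $2m$ merged vertices at pairwise distance at least three. If we substitute only for the corresponding $2m$ pairs, then some multigraph $\widetilde F$ survives in which the merged vertices are still this far apart. Let $F$ be its underlying simple graph, and let $\Pi$ consist of the $2m$ pairs and singletons.

Every edge of $F$ has an end $v$ of weight one. By the second condition, the edge has multiplicity two if $v\notin Y$ and $v$ is a leaf of $F$, and multiplicity one otherwise. So $F$ determines $\widetilde F$. The coefficient of $\widetilde F$ is therefore not cancelled when we reduce using $x^2=x$, and $F$ occurs in $q_{I,Y}/\Pi$. Each merged vertex either has at least three neighbours, or is joined by double edges to two leaves. It is thus the centre of a claw or the middle of a tail. This gives $m$ disjoint claws or $m$ disjoint tails, a contradiction.
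\end{proof}

\subsection{The Pfaffian form}\label{pfaff}

Let $\mathbb{W}$ be a real vector space with a non-degenerate symmetric bilinear form $\langle\cdot,\cdot\rangle$. We use the fundamental theorems of invariant theory for orthogonal groups, in the following form (see \cite{GW}).
\begin{enumerate}
\item[(I1)] Tensor representations of $O(\mathbb{W})$ are completely reducible. Every invariant linear functional on a tensor power of $\mathbb{W}$ is a linear combination of \emph{complete contractions}, which pair up the tensor factors using the form.
\item[(I2)] Let $\eta=(\eta_1,\ldots,\eta_r)\in\mathbb{W}^r$ and $B(\eta)=\sum_j\eta_j\otimes\eta_j$. A polynomial in $\eta$ that is invariant under the action of $O(r)$ on the indices is a polynomial in $B(\eta)$. A polynomial on symmetric tensors that vanishes at every $B(\eta)$ lies in the ideal generated by the minors of order $r+1$.
\end{enumerate}

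\begin{thm}\label{normal}
For every $N$ there exists $c$ such that every invariant $g$ with $\nu(g)\leq N$ is a linear combination of Pfaffian invariants with at most $c$ roots.
\end{thm}
\begin{proof}
Since $g$ is an invariant, it equals its average over all relabellings. So it suffices to treat the average of one term from Lemma \ref{degree-two}. We may work over $\mathbb{R}$, because a rational vector in the real span of rational vectors lies in their rational span. Write $k_i=|U_i|$.

\emph{A polynomial in symmetric tensors.} Give $\mathbb{W}$ a form of signature $(k+1,k+1)$, so that every real symmetric matrix of order at most $k$ is a Gram matrix. Substitute $x_{uv}=\langle\xi_u,\xi_v\rangle$ in $\widetilde q$. The result is linear in $\xi_u\otimes\xi_u$ for each $u\in U$, linear in $\xi_v$ for each $v\in Y$, and symmetric within each class. It is therefore the polarisation of an $O(\mathbb{W})$-invariant polynomial $P$, which has degree $k_i$ in a symmetric tensor $B_i$ for each class, and is linear in each $\xi_v$ with $v\in Y$. Let $\tr$ be the linear functional with $\tr(\xi\otimes\xi)=\langle\xi,\xi\rangle$.

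Call the class $U_i$ \emph{large} if $k_i>2M$, and in that case put $r_i=k_i-2M$. We claim that $P$ lies in the ideal generated by $\tr B_i$ and the minors of $B_i$ of order $r_i+1$.

To see this, let $B_i=B(\eta)$ with $\eta\in\mathbb{W}^{r_i}$, and suppose that $\tr B_i=0$. The Gram matrix of $\eta$ has trace zero, so it is orthogonally similar to a matrix with zero diagonal. Without changing $B_i$, we may thus assume that $\langle\eta_j,\eta_j\rangle=0$ for all $j$. Expanding multilinearly, we write $P$ as a linear combination of values of $\widetilde q$ in which each vertex of $U_i$ is assigned one of the $r_i$ vectors $\eta_j$. Each such assignment gives equal vectors to $M$ disjoint pairs. Hence $P=0$, by the third condition of Lemma \ref{degree-two}.

As a polynomial in $\eta$, then, $P$ vanishes on the real zeros of the quadratic form $\tr B(\eta)$. This form is non-degenerate and indefinite, in at least four variables, so it divides $P$. The quotient is $O(r_i)$-invariant, and by (I2) it is a polynomial $P'$ in $B(\eta)$ and the remaining variables. Now $P-(\tr B_i)P'$ vanishes at every $B(\eta)$, and the claim follows from the second part of (I2).

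\emph{Contractions.} The ideals just found involve disjoint sets of variables, so $P$ lies in their product. Let $\bigwedge^jB$ denote the tensor of minors of $B$ of order $j$. Modulo the traces $\tr B_i$, the polynomial $P$ is then a linear functional of
$$\bigotimes_{i\text{ large}}\Big({\textstyle\bigwedge^{r_i+1}}B_i\otimes B_i^{\otimes(2M-1)}\Big)\otimes\bigotimes_{i\text{ not large}}B_i^{\otimes k_i}\otimes\bigotimes_{v\in Y}\xi_v.$$
By (I1) we may take this functional to be invariant, and hence a linear combination of complete contractions.

Now polarise, at vectors whose Gram matrix is the adjacency matrix of $H[U\cup Y]$. All multiples of the traces disappear, since $\langle\xi_u,\xi_u\rangle=0$. In each term of the polarisation, at most $2M$ vertices of $U_i$ fill the single factors $B_i$. Call these vertices, together with those of $R\cup Y$, the \emph{roots}; their number is bounded. The remaining set $U_i'\subseteq U_i$ contributes a multiple of $\big(\bigwedge_{u\in U_i'}\xi_u\big)\otimes\big(\bigwedge_{u\in U_i'}\xi_u\big)$.

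Introduce anticommuting variables $\psi_{u1},\psi_{u2}$ for each $u\in\bigcup_iU_i'$, and let $\int$ denote the coefficient of $\prod_u\psi_{u1}\psi_{u2}$. Expanding the wedge products shows that each contraction is a multiple of $\int\Omega$, where $\Omega$ has one factor for each contracted pair. This factor is
\begin{equation}\label{factors}
x_{vv'},\qquad\sum_{u\in U_i'}x_{vu}\psi_{us}\qquad\text{or}\qquad\sum_{u\in U_i',\ u'\in U_j'}x_{uu'}\psi_{us}\psi_{u's'},
\end{equation}
according as two, one or none of the paired positions belong to roots. Here $v$ and $v'$ are roots, $s,s'\in\{1,2\}$ specify copies of the wedge products, and $x_{uu}=0$.

\emph{Pfaffians.} Finally we sum $[H\text{ agrees with }\chi]\int\Omega$ over all relabellings. Fix the image $r$ of the tuple of roots. The condition on the roots imposed by $\chi$, together with the factors $x_{vv'}$, gives a function $w(H[r])$. The other vertices of $H$ fall into classes $V_i$ according to their neighbours in the image of $R$. We must require these classes to have the prescribed sizes, and sum over the choices of the vertices in $V_i$ that represent $I$. Say that there are $n_i$ of these.

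Both are achieved by introducing variables $\psi_{u1},\psi_{u2}$ for all vertices outside $r$, extending the sums in \eqref{factors} from $U_i'$ to $V_i$, and multiplying $\Omega$ by $\prod_i\big(\sum_{u\in V_i}\psi_{u1}\psi_{u2}\big)^{n_i}$. Indeed, every monomial of the product contains the prescribed number of variables $\psi_{u1}$ from each class, so the integral vanishes when the sizes are wrong. When they are right, it gives the required sum up to a constant factor.

The number of linear factors is even, and we multiply them in pairs. The integrand is now a product of $k-|r|$ quadratic forms in the variables $\psi$, whose coefficients at $(u,v)$ depend only on $H[r,u,v]$, or on $H[r,u]$ if $u=v$. These forms commute. Their product is therefore a linear combination of powers $\Theta^{k-|r|}$, where each $\Theta$ is a rational linear combination of them, with all coefficients independent of $H$ and $r$. Since $\int\Theta^{k-|r|}$ is $(k-|r|)!$ times the Pfaffian of the skew-symmetric matrix of $\Theta$, summing over $r$ gives a linear combination of Pfaffian invariants.
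\end{proof}

\section{The dichotomy and its consequences}\label{conseq}

\begin{proof}[Proof of Theorem \ref{main}]
The first condition implies the second by Theorem \ref{normal}. The second implies the first by Lemma \ref{pf-claw}, since the value of a claw test is linear in $g$. The third implies the first by Theorem \ref{noclaws} and Lemma \ref{fourth}.

Suppose that $\nu(g_k)\leq N$ and $F\in\supp(g_k)$. By Lemma \ref{vanish}, $\Gamma(F,\kappa)\neq0$ for some $\kappa$. By Lemma \ref{tests}, $F$ has at most $N$ disjoint claws, and so has treewidth at most $4N+2$. Thus the first condition implies the third. The statements about complexity now follow from Theorem \ref{cdm}, together with the membership in \#W[1] noted in Section \ref{model}.
\end{proof}

The following sufficient conditions involve no identification of vertices, and no assumption of monotonicity or positivity.

\begin{cor}\label{patterns}
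If the graphs occurring in the polynomials $p_{g_k}$ contain unboundedly many disjoint claws, then computing $f_{g_k}(G)$ is \#W[1]-hard. In particular, \ISWP$(\Phi)$ is \#W[1]-complete if there are unboundedly many disjoint claws in the graphs that are edge-minimal subject to satisfying $\Phi$ under some labelling.
\end{cor}
\begin{proof}
Apply Lemma \ref{tests} with the partition into singletons. For the second statement, such an edge-minimal graph $H$ has coefficient $g_k(H)>0$.
\end{proof}

For $\{0,1\}$-valued invariants the Pfaffian cancellations disappear, and the theorem specialises to the criterion conjectured in \cite{CDN}. The deduction uses the granularity of Fourier coefficients, in the spirit of Nisan and Szegedy \cite{NS}.

\begin{cor}
If every $g_k$ takes values in $\{0,1\}$, then the claw numbers $\nu(g_k)$ are bounded if and only if the graphs occurring in the polynomials $p_{g_k}$ have bounded vertex cover number.
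\end{cor}
\begin{proof}
Merging vertices does not increase the vertex cover number, so one direction follows from Lemma \ref{tests}. For the other, let $\nu(g)<N$, and choose constants $M_0,\ldots,M_N$ with $M_N=0$ and each $M_j$ sufficiently large in terms of $N$ and $M_{j+1}$. It suffices to show that no graph occurring in $p_g$ has $M_0$ disjoint edges.

Otherwise, take the largest $j<N$ such that some occurring graph $H$ contains $j$ claws and $M_j$ further edges, all disjoint. Differentiate $p_g$ with respect to the edges of these claws and $M_{j+1}$ of the further edges. Let $R$ be the set of their endpoints, and put $r=|R|\leq4N+2M_{j+1}$. Substitute values from $\{0,1\}$ for the other variables meeting $R$, in such a way that $H-R$ still occurs. The resulting polynomial $q$ has integer coefficients, is at most $2^r$ in absolute value at $0/1$ points, and is class-invariant with at most $2^r$ classes. Its degree $e$ is at least $M_j-M_{j+1}$. By the choice of $j$, and since $\nu(g)<N$, its monomials have maximum degree at most two.

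Take a monomial of degree $e$, with $s\geq e$ non-isolated vertices. On these vertices it has at most $2^s\lfloor s/2\rfloor!$ automorphisms, while at least $s!/2^{rs}$ permutations preserve the classes. So $q$ has at least $(s/2)^{s/2}2^{-(r+1)s}$ monomials of top degree. Each gives a Fourier coefficient of absolute value at least $2^{-s}$. Parseval's identity yields $4^r\geq(s/2)^{s/2}2^{-(r+3)s}$, which is false when $M_j$ is sufficiently large.
\end{proof}

\section{Conclusions and Open Problems}

We have classified \ISWP$(\Phi)$ for every computable labelled property $\Phi$, and more generally all computable families of linear combinations of $k$-vertex subgraph counts. There are exactly two possibilities:
\begin{itemize}
\item claw tests of unbounded size have non-zero value, and the problem is \#W[1]-hard; or
\item the invariants are linear combinations of Pfaffian invariants with boundedly many roots, and the problem is in FPT.
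\end{itemize}
The hardness proof makes no use of the multicolour version, and so meets the challenge at the end of \cite{families}.

The classification is qualitative. Our bounds relating the claw number, the number of roots and the treewidth of the expansion grow very quickly, and we have not tried to optimise them. It would be interesting to find their true growth rates, and hence to estimate the best exponent of $n$ for a given invariant.

It is also natural to ask what happens when we count modulo a prime. We used characteristic zero in the definition of $Q_F$, in Lemma \ref{exchange} and in the invariant theory. Since permanents can be computed efficiently modulo powers of two, we expect the list of tractable problems to be longer in that setting.

\end{document}
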